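# Translates of the trivial representation, Steinberg representations, and the categorical local Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any quasi-split reductive group over a nonarchimedean local field, and let $\varphi_0$ be the semisimple parameter of its trivial representation. We prove the Fargues–Scholze categorical conjecture for the principal part of the category of sheaves on $\mathrm{Bun}_G$ with parameter $\varphi_0$: the Whittaker functor identifies this part with the whole category of coherent complexes supported over $\varphi_0$. The generalized Steinberg representations of all basic inner forms go to explicit shifted line bundles on the Vogan stack.

**Contents:** Introduction. 1. Bundles and Eisenstein series. 2. Parameters and translation functors. 3. Translates of the trivial representation. 4. The Whittaker functor. 5. Applications to principal series. Appendix: the monodromy. References.

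## Introduction

Fargues [F] proposed to view the local Langlands correspondence as a geometric Langlands correspondence on the Fargues–Fontaine curve.

Fargues and Scholze [FS] constructed an action of the perfect complexes on the stack $\mathrm{Par}$ of $L$-parameters on the category $D(\mathrm{Bun}_G)$ of $\ell$-adic sheaves on the stack of $G$-bundles. Let $\mathcal W$ be the Whittaker sheaf, and let $c_\psi$ be the right adjoint of $\mathcal F\mapsto\mathcal F*\mathcal W$. Their conjecture [FS, Conj. X.1.4] says that $c_\psi$ is an equivalence from compact sheaves to coherent complexes. See [Han] for an exposition.

The conjecture is known for tori [Zo]. Generic parameters are studied in [Ham] and [C]. Hansen and Mann [HM] treat $GL_n$ and other groups under a conjectural compatibility with Eisenstein series. Zhu [Zh] has proved a tame equivalence for the stack of isocrystals. His category is compared with $D(\mathrm{Bun}_G)$ in [GHILZ], but the compatibility of the two spectral actions remains conjectural. For the Iwahori block, functors to coherent sheaves were constructed without $\mathrm{Bun}_G$ in [He] and [BCHN], and Hellmann's computations for $GL_n$ indicate what the images of the generalized Steinberg representations should be.

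Here we work at the semisimple parameter $\varphi_0$ shared by the trivial and the Steinberg representation. Genericity fails there for every simple root, the stack $\mathrm{Par}$ is singular, and the strata of $\mathrm{Bun}_G$ interact. Let $\mathcal A$ be the thick subcategory of $D(\mathrm{Bun}_G)$ generated by the Hecke translates of the trivial representation. It is also generated by the Borel Eisenstein series with parameter $\varphi_0$ (Proposition 18), so we call it the *principal part*. Our main result, Theorem 16, states that
$$c_\psi:\mathcal A\longrightarrow \mathrm{Coh}(\mathrm{Par})_{\varphi_0}\tag{$*$}$$
is an equivalence. The target consists of *all* bounded coherent complexes supported over $\varphi_0$. There is no condition on the type of $G$, on its ramification, or on the characteristic of the field or its residue field.

We do not determine the fibre of the Fargues–Scholze parametrization over $\varphi_0$. It is expected to consist of constituents of unramified principal series. Whenever this is so, $\mathcal A$ contains every compact sheaf with parameter $\varphi_0$, and $(*)$ is the full conjecture over $\varphi_0$ (Corollary 19). Theorem 16 does not depend on this expectation.

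The proof splits the Hecke operators into invertible translation functors, using eigenvalues of Frobenius. A similar splitting is used in the generic case in [Ham]. We show that translations move the constant sheaves on Harder–Narasimhan truncations in the simplest possible way (Theorem 9). Two exact triangles for each simple root then give all basic stalks and all extension groups. One of the triangles has to be matched with the monodromy operator, which is done in the appendix. The link between monodromy and extensions of generalized Steinberg representations was found by Dat [D] for Drinfeld's spaces.

NOTATION AND CONVENTIONS:

$F$ is a nonarchimedean local field with residue field $\mathbb F_q$, Galois group $\Gamma$, Weil group $W_F$ and inertia group $I_F$. We put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\nmid q$, and fix $\sqrt q\in\Lambda$. We use the six operations as in [HHS], [HM]. The symbol $\mathrm{Ind}$ denotes unnormalized induction.

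$G\supset B\supset T$ is a quasi-split reductive group with a Borel pair. We put
$$X=X_*(T),\qquad Y=X_\Gamma=X^*(\widehat T^{\,\Gamma}),\qquad \mathfrak a=Y\otimes\mathbb Q=(X\otimes\mathbb Q)^\Gamma ,$$
and use the same letter for an element and its images in $Y$ and $\mathfrak a$.

$\Delta$ is the set of $\Gamma$-orbits of simple coroots, and $r=\#\Delta$. An orbit $i$ has a single image $\alpha_i\in Y$. We write $\alpha_K=\sum_{i\in K}\alpha_i$ and $|\eta|=\langle2\rho,\eta\rangle$. The linear form $\omega_i$ on $\mathfrak a$ vanishes on central elements and satisfies $\omega_i(\alpha_k)=\delta_{ik}$. We write $\nu\le\xi$ if $\xi-\nu$ is a nonnegative combination of the $\alpha_i$.

$P^i$ is the standard maximal parabolic subgroup omitting $i$. Its Levi subgroup is $M^i$ and its opposite is $P^{i,-}$. For a parabolic subgroup $Q$, $\rho_Q$ is half the sum of the roots of its unipotent radical, and $\delta_Q$ is its modulus character.

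The stratum of $b\in B(G)$ is embedded in $\mathrm{Bun}_G$ by $j_b$, and $j=j_1$. Sheaves on it are complexes of smooth representations of $G_b(F)$. For a locally closed substack $Z$, $1_Z$ is the constant sheaf on $Z$ extended by zero.

Degrees and slopes are those of bundles, so $\mathcal O(1)$ has degree $1$. The Hecke operator $T_V$ raises the degree by the weights of $V$. The opposite convention differs by the Chevalley involution of $\mathrm{Par}$, which does not affect $(*)$.

## 1. Bundles and Eisenstein series

A $G$-bundle $\mathcal E$ has a degree in $\pi_1(G)_\Gamma=Y/\sum\mathbb Z\alpha_i$ and a dominant slope $\nu(\mathcal E)\in\mathfrak a$. For a degree $c$ and a dominant $\xi\in\mathfrak a$ with the same central component, set
$$U(c,\xi)=\{\mathcal E:\ \deg\mathcal E=c,\ \nu(\mathcal E)\le\xi\}.$$
For dominant $\eta\in Y$, put $U_\eta=U(\eta,\eta)$. We need the following Harder–Narasimhan theory (see [FS, Ch. III and Cor. IV.1.23], [CFS, Sect. 1], [HI]).

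**Fact 1.** *(i) The degree indexes the connected components of $\mathrm{Bun}_G$, and $U(c,\xi)$ is open and quasi-compact.*

*(ii) If $\mathcal E$ has a reduction to a standard parabolic subgroup whose Levi bundle has slope $\nu_M$, then $\nu_M\le\nu(\mathcal E)$.*

*(iii) There is a unique such reduction for which the Levi bundle is semistable and its slope is positive on the roots of the unipotent radical. This slope is $\nu(\mathcal E)$. The stratum of $\mathcal E$ is the stack of parabolic bundles with this Levi bundle.*

Call $i$ a *break* of a dominant $\nu$ if the simple roots corresponding to $i$ are positive on $\nu$. By (iii), if $\eta\in Y$ lifts $\deg\mathcal E$, then
$$\omega_i(\nu(\mathcal E))\in\omega_i(\eta)+\mathbb Z\qquad\text{for every break $i$ of }\nu(\mathcal E).\tag{1.1}$$

**Lemma 2.** *Let $\nu,\xi$ be dominant with the same central component. If $\omega_i(\nu)\le\omega_i(\xi)$ for every break $i$ of $\nu$, then $\nu\le\xi$.*

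*Proof.* Write $\xi-\nu=\beta+\beta'$, where $\beta'\ge0$ involves the breaks and $\beta$ involves the other $\alpha_k$. A simple root $a$ outside the breaks vanishes on $\nu$ and is nonpositive on $\beta'$, so $\langle a,\beta\rangle\ge0$. The inverse of a Cartan matrix has nonnegative entries, hence $\beta\ge0$. $\square$

Let $P$ be a standard parabolic subgroup with Levi subgroup $M$. Let $Q$ be any parabolic subgroup with the same Levi subgroup. Using
$$\mathrm{Bun}_M\xleftarrow{\ \mathfrak q\ }\mathrm{Bun}_Q\xrightarrow{\ \mathfrak p\ }\mathrm{Bun}_G,$$
we define
$$\mathrm{Eis}_Q(C)=\mathfrak p_!\,\mathfrak q^*\bigl(C\otimes(\delta_Q/\delta_P)^{1/2}\bigr).\tag{1.2}$$
Up to a shift on each component, this is the normalized Eisenstein series [HHS] of $C\otimes\delta_P^{-1/2}$. In particular $\mathrm{Eis}_P=\mathfrak p_!\mathfrak q^*$. Over a semistable $M$-bundle whose slope is central in $G$, the functor $\mathfrak p_!\mathfrak q^*$ is ordinary parabolic induction. Indeed, bundles of slope zero have no $H^1$ (cf. [HI]).

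**Lemma 3.** *Let $\eta\in Y$ be strictly dominant, with $\eta-\alpha_i$ dominant. Then there is an exact triangle*
$$1_{U_{\eta-\alpha_i}}\longrightarrow 1_{U_\eta}\longrightarrow\mathrm{Eis}_{P^i}\bigl(1_{U^{M^i}_\eta}\bigr).$$

*Proof.* By Lemma 2 and (1.1), the complement $Z=U_\eta\smallsetminus U_{\eta-\alpha_i}$ is defined in $U_\eta$ by the equation $\omega_i(\nu)=\omega_i(\eta)$.

Let $\widetilde Z$ be the stack of $P^i$-bundles whose Levi bundle lies in $U^{M^i}_\eta$. The slope of such a Levi bundle is $\eta-\sum_{k\ne i}c_k\alpha_k$ with $c_k\ge0$, so it is $G$-dominant and has a break at $i$. The given reduction is therefore a coarsening of the Harder–Narasimhan reduction. Conversely, the slope of any bundle in $Z$ has this form. Hence $\widetilde Z\to Z$ is bijective on geometric points.

By Fact 1(ii), $\widetilde Z$ is the whole preimage of $U_\eta$ in the component of degree $\eta$ of $\mathrm{Bun}_{P^i}$. Drinfeld's compactification of this component is proper over $\mathrm{Bun}_G$ [HHS, Thm 1.2.2]. Its boundary points give reductions on which $\omega_i$ exceeds $\omega_i(\eta)$, so there are none over $U_\eta$. Thus $\widetilde Z\to Z$ is proper and bijective, and the third term is $1_Z$. $\square$

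Let $\chi:W_F\to q^{\mathbb Z}$ be the character of $\Lambda(-1)$. Choose $\sigma\in W_F$ with $\chi(\sigma)=q$, and an even $m>0$ such that $\gamma=\sigma^m$ acts trivially on $\widehat G$. Put $\kappa=q^m$. For any representation $V$ of $\widehat G$, the element $\gamma$ acts on $T_V$.

We write $V^\mu$ for a weight space. For $d\in\pi_1(M)$, $V^d$ is the sum of the $V^\mu$ with $\mu\mapsto d$. For a Borel subgroup the next result is in [Ham, Sect. 6], following [BG]. The argument is the same in general.

**Proposition 4.** *The complex $T_V\mathrm{Eis}_Q(C)$ has a finite $\gamma$-equivariant filtration with graded pieces*
$$\mathrm{Eis}_Q(T_{V^d}C)\,[-\langle2\rho_Q,d\rangle]\,(-\langle\rho_P,d\rangle).\tag{1.3}$$

*Proof.* By base change, $T_V\mathfrak p_!\mathfrak q^*C$ is a direct image with compact supports from the stack of modifications $\mathcal E'\dashrightarrow\mathcal E$ together with a $Q$-reduction of $\mathcal E'$. On geometric points, this reduction induces one of $\mathcal E$. Stratify by the type $d$ of the resulting modification of $M$-bundles. These are the strata given by the semi-infinite orbits, and the stratum $d$ is a component $\mathrm{Hck}_Q^d$ of the Hecke stack of $Q$.

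Push forward first along
$$\mathrm{Hck}_Q^d\to\mathrm{Hck}_M^d\times_{\mathrm{Bun}_M}\mathrm{Bun}_Q,$$
where the last factor records $\mathcal E$ with its reduction. The Satake sheaf of $V$ goes to its constant term. By [FS, VI.7 and VI.11], this is the Satake sheaf of $V^d$, shifted by $[-\langle2\rho_Q,d\rangle]$ and twisted by $(-\langle\rho_Q,d\rangle)$. The projection formula and base change now give $\mathfrak p_!\mathfrak q^*T_{V^d}C$ with the same shift and twist.

Finally, by class field theory, tensoring $C$ with $\delta_Q^{1/2}$ twists $T_{V^d}C$ by $(\langle\rho_Q,d\rangle)$, and likewise for $P$. This is the usual cancellation of Tate twists in normalized induction (see [Ham, Sect. 6], [HI]). Inserting the character in (1.2) gives (1.3). $\square$

## 2. Parameters and translation functors

We represent the semisimple parameter of the trivial representation by
$$\varphi_0(w)=(2\rho)\bigl(\chi(w)^{1/2}\bigr)\rtimes w .$$
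It is also its Fargues–Scholze parameter, by compatibility with tori and parabolic induction [FS, IX.6.4 and Cor. IX.7.3]. Let $\mathfrak m\subset\mathcal O(\mathrm{Par})$ be the corresponding maximal ideal.

Put $H=\widehat T^{\,\Gamma}$. Let $f_i\in\widehat{\mathfrak g}$ be the sum of the negative simple root vectors of the pinning over the orbit $i$. On $H^\circ$ put $t_i=\alpha_i-1$, and complete the $t_i$ to local coordinates $(t_i,z_1,\dots,z_s)$ at $1$. Here $s$ is the rank of $X^*(G)^\Gamma$. Define
$$\mathcal Y=\bigl[\{(h,x)\in H^\circ\times\mathbb A^\Delta:\ t_i(h)\,x_i=0\text{ for all }i\}/H\bigr].\tag{2.1}$$
The locus $h=1$ is the *Vogan stack* $\mathcal V=[\mathbb A^\Delta/H]$. We map $\mathcal Y$ to $\mathrm{Par}$ by sending $(h,x)$ to the Weil–Deligne parameter which agrees with $\varphi_0$ on $I_F$, takes $\sigma$ to $h\varphi_0(\sigma)$, and has monodromy $N=\sum x_if_i$.

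**Lemma 5.** *This map is étale near $\mathcal V$. It identifies the completion of $\mathcal Y$ along $\mathcal V$ with the completion of $\mathrm{Par}$ along the fibre over $\varphi_0$.*

*Proof.* We use the Weil–Deligne description [FS, VIII.2]. The parameters whose restriction to $I_F$ is conjugate to that of $\varphi_0$ form the open and closed substack
$$\bigl[\{(g,N)\in\widehat G^{I_F}\sigma\times\widehat{\mathfrak g}^{I_F}:\ \mathrm{Ad}(g)N=q^{-1}N\}/\widehat G^{I_F}\bigr].$$
The element $g_0=\varphi_0(\sigma)$ is semisimple. The centralizer of $g_0^m$ in $\widehat G$ is $\widehat T$, so the centralizer of $g_0$ in $\widehat G^{I_F}$ is $H$. By Luna's theorem [L], a neighbourhood of $g_0$ in $H^\circ g_0$ is an étale slice for $\widehat G^{I_F}\sigma$.

On the part of $\widehat{\mathfrak g}^{I_F}$ of height $k$, the eigenvalues of $\mathrm{Ad}(g_0)$ are $q^k$ times roots of unity. Hence its $q^{-1}$-eigenspace is spanned by the $f_i$. For $h$ near $1$, the equation on $N$ forces $N=\sum x_if_i$ and then reads $t_i(h)x_i=0$. $\square$

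Each $\eta\in Y$ gives a line bundle $\mathcal O(\eta)$ on $\mathcal Y$. The vector bundle attached to $V$ becomes $\bigoplus_\mu V^\mu\otimes\mathcal O(\mu)$, and $x_i$ is a map $\mathcal O(\eta)\to\mathcal O(\eta-\alpha_i)$.

By [FS, X.1], $\mathrm{Perf}(\mathrm{Par})$ acts on $D(\mathrm{Bun}_G)$. The vector bundle of $V$ acts as $T_V$, compatibly with the Weil group. Let $\mathcal D\subset D(\mathrm{Bun}_G)$ be the full subcategory of objects $A$ with $A[1/f]=0$ for all $f\in\mathfrak m$. A compact object lies in $\mathcal D$ exactly when a power of $\mathfrak m$ annihilates it.

Quasi-coherent complexes supported over $\varphi_0$ form a symmetric monoidal category which acts unitally on $\mathcal D$. By Lemma 5, this is the category of complexes on $\mathcal Y$ supported on $\mathcal V$. Its unit is the local cohomology $R\Gamma_{\mathcal V}\mathcal O$.

**Definition 6.** *For $\eta\in Y$, let $\Theta_\eta$ be the action of $R\Gamma_{\mathcal V}\mathcal O(\eta)$ on $\mathcal D$. Put $S_\eta=\Theta_\eta[\,|\eta|\,]$.*

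These are autoequivalences, and $\Theta_\eta\Theta_{\eta'}\cong\Theta_{\eta+\eta'}$. On $\mathcal D$ we have
$$T_V\cong\bigoplus_{\mu\in X}V^\mu\otimes\Theta_\mu,\qquad N=\sum_i f_i\otimes x_i ,\tag{2.2}$$
and $\gamma$ acts on the summand $\mu$ by $\mu(h)^m\kappa^{|\mu|/2}$.

Suppose that a power of $\mathfrak m$ annihilates $A$. Then $\mu(h)$ acts unipotently. For dominant $\lambda\in X$, let $V_\lambda$ be the irreducible representation of highest weight $\lambda$. We obtain
$$\Theta_\lambda A=(T_{V_\lambda}A)^{\rm top},\qquad\Theta_{-\lambda}A=(T_{V_\lambda^*}A)^{\rm bot},\tag{2.3}$$
where the superscripts denote the generalized eigenspaces of $\gamma$ for $\kappa^{|\lambda|/2}$ and $\kappa^{-|\lambda|/2}$. Every element of $Y$ is the image of a difference of dominant elements of $X$. Hence the $\Theta_\eta$ preserve compact objects.

Let $\Lambda_c$ be the constant sheaf on the component of degree $c$.

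**Lemma 7.** *The ideal $\mathfrak m$ annihilates $\Lambda_c$, and also $1_U$ for every quasi-compact open $U$. Moreover $S_\eta\Lambda_c\cong\Lambda_{c+\eta}$.*

*Proof.* By connectedness, $\mathcal O(\mathrm{Par})$ acts on $\Lambda_c$ by scalars. For $U$ in this component it acts on $1_U$ by the same scalars, since $\mathrm{End}(1_U)=\mathrm{Hom}(1_U,\Lambda_c)$. Taking $1_U=j_!1$ shows that $\mathfrak m$ annihilates $\Lambda_0$.

The complex $T_{V_\lambda}\Lambda_c$ is an iterated extension of shifts of $\Lambda_{c+\lambda}$, with multiplicities given by the intersection cohomology of a Schubert variety. For $c=0$ it is nonzero and annihilated by $\mathfrak m$. So $\mathfrak m$ annihilates every $\Lambda_\lambda$.

The element $\gamma$ acts on the degree $k$ part of this cohomology by $\kappa^{k/2}$. The top degree is $|\lambda|$, and it has rank one. Thus (2.3) gives the last assertion for dominant elements, and invertibility gives it in general. $\square$

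The sheaves $1_U$ are compact [FS, VII.7]. Hence $1_Z$ is a compact object of $\mathcal D$ whenever $Z$ is a difference of quasi-compact open substacks.

All these constructions apply to a standard Levi subgroup $M$, with the parameter of its own trivial representation.

**Lemma 8.** *Let $C$ be a compact object of $\mathcal D^M$ such that $\mathrm{Eis}_Q(C)$ is a compact object of $\mathcal D$. Then for every $\eta\in Y$,*
$$S_\eta\,\mathrm{Eis}_Q(C)\cong\mathrm{Eis}_Q(S^M_\eta C)\,[\langle2\rho_P-2\rho_Q,\eta\rangle].$$

*Proof.* Apply (2.2) for $M$ to the pieces (1.3). The weight $\mu$ contributes the generalized eigenvalue
$$\kappa^{\langle\rho_M+\rho_P,\mu\rangle}=\kappa^{|\mu|/2}.$$
So only $\mu=\lambda$ contributes to the top eigenspace for $V_\lambda$, and only $\mu=-\lambda$ to the bottom eigenspace for $V_\lambda^*$. By (2.3) this proves the formula for $\eta=\pm\lambda$. In particular $S^M_{\pm\lambda}C$ again satisfies the hypothesis, and we may iterate. $\square$

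## 3. Translates of the trivial representation

We set
$$A_\eta=S_\eta(j_!1),\qquad\eta\in Y.$$
By (2.2), the $A_\eta$ generate $\mathcal A$ as a thick subcategory.

**Theorem 9.** *For dominant $\lambda\in X$,*
$$S_\lambda\,1_{U(c,\xi)}\cong1_{U(c+\lambda,\,\xi+\lambda)}.\tag{3.1}$$

*Proof.* Write $U$ and $U^+$ for the two open substacks.

Suppose that $T_{V_\lambda}1_U$ has a nonzero stalk at $\mathcal E$. Then $\mathcal E$ is a modification, bounded by $\lambda$, of some $\mathcal E'\in U$. Transport the Harder–Narasimhan reduction of $\mathcal E$ to $\mathcal E'$. Its degree decreases by a weight of $V_\lambda$. Fact 1(ii) gives
$$\omega_i(\nu(\mathcal E))-\omega_i(\lambda)\le\omega_i(\xi)$$
at every break of $\nu(\mathcal E)$, so $\mathcal E\in U^+$ by Lemma 2. Thus $S_\lambda1_U$ vanishes outside $U^+$.

Choose a quasi-compact open $U'\supset U$ of degree $c$, so large that $T_{V_\lambda}1_{U'}$ and $T_{V_\lambda}\Lambda_c$ agree on $U^+$. By (2.3) and Lemma 7, $S_\lambda1_{U'}$ restricts to $\Lambda$ on $U^+$. It remains to show that $S_\lambda j_{b!}1$ vanishes on $U^+$ for every stratum $b$ of $U'\smallsetminus U$.

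Let $\nu$ be the slope of this stratum. By Lemma 2, $\omega_i(\nu)>\omega_i(\xi)$ for some break $i$ of $\nu$. By Fact 1(iii), $j_{b!}1=\mathrm{Eis}_P(C)$, where $C$ is the constant sheaf on a semistable stratum of $\mathrm{Bun}_M$ of slope $\nu$. Lemma 8 gives
$$S_\lambda j_{b!}1=\mathrm{Eis}_P(S_\lambda^MC).$$
By Fact 1(ii), any bundle $\mathcal E$ at which this sheaf is nonzero satisfies
$$\omega_i(\nu(\mathcal E))\ge\omega_i(\nu+\lambda)>\omega_i(\xi+\lambda).$$
So $\mathcal E\notin U^+$. $\square$

For basic $b$, let $\eta_b\in Y$ be the unique lift of the degree of its bundle such that
$$-1<\omega_i(\eta_b)\le0\quad\text{for all }i.\tag{3.2}$$

**Corollary 10.** *If $\eta$ is dominant, then $A_\eta\cong1_{U_\eta}$. If $b$ is basic, then $A_{\eta_b}\cong j_{b!}1$.*

*Proof.* It suffices to compare the two sides after applying $S_\lambda$, with $\lambda$ sufficiently dominant. The first assertion is then (3.1).

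For the second, let $\nu$ be the central slope of the bundle of $b$. We need
$$U(\eta_b+\lambda,\nu+\lambda)=U_{\eta_b+\lambda}.$$
By (1.1) and (3.2), the two sides impose the same inequality at every break. Now apply Lemma 2. $\square$

Put $\Delta_b=\{i:\omega_i(\eta_b)=0\}$. Parabolic subgroups of $G_b$ correspond to reductions of its bundle with central slope. So their conjugacy classes are indexed by the subsets $K\subset\Delta_b$ of omitted roots. Choose standard representatives $P_b^K$, and define the *generalized Steinberg representations*
$$v_K=\mathrm{Ind}_{P_b^K}^{G_b}1\Big/\sum_{K'\subsetneq K}\mathrm{Ind}_{P_b^{K'}}^{G_b}1 .$$
They are irreducible and pairwise distinct. The constituents of $\mathrm{Ind}_{P_b^K}1$ are the $v_{K'}$ with $K'\subset K$, each occurring once [BW, X.4]. We have $v_\emptyset=1$ and $v_{\Delta_b}=\mathrm{St}$. For $i\in\Delta_b\smallsetminus K$, induction in stages gives
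$$0\to v_K\to\mathrm{Ind}_{P_b^{\{i\}}}^{G_b}\bigl(v_K^{M^i}\bigr)\to v_{K\cup\{i\}}\to0.\tag{3.3}$$

**Proposition 11.** *(i) For all $\eta$ and $i$ there is an exact triangle*
$$A_{\eta-\alpha_i}\xrightarrow{\ y_i\ }A_\eta\longrightarrow\mathrm{Eis}_{P^i}(A^{M^i}_\eta).\tag{3.4}$$

*(ii) For basic $b$ and $K\subset\Delta_b$,*
$$j_{b!}v_K\cong A_{\eta_b-\alpha_K}[\#K].\tag{3.5}$$

*(iii) For all $\eta$ and $i$ there is an exact triangle*
$$\mathrm{Eis}_{P^{i,-}}(A^{M^i}_\eta)[\langle4\rho_{P^i},\eta\rangle]\longrightarrow A_\eta\xrightarrow{\ x'_i\ }A_{\eta-\alpha_i}[2].\tag{3.6}$$

*Proof.* (i) For sufficiently dominant $\eta$, this is Lemma 3 combined with Corollary 10. Lemma 8 translates it to every $\eta$.

(ii) We use induction on $\#K$, for all groups at once. The case $K=\emptyset$ is Corollary 10. Let $i\in\Delta_b\smallsetminus K$. For $k\ne i$, the forms $\omega_k$ for $G$ and for $M^i$ differ by a multiple of $\omega_i$. So $\eta_b$ also satisfies (3.2) for $M^i$.

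Take $\lambda$ sufficiently dominant and put $\eta=\eta_b-\alpha_K+\lambda$. Apply $S_\lambda j_{b!}[-\#K]$ to the first map in (3.3). By induction and Lemma 8, we get a nonzero map
$$1_{U_\eta}\to\mathrm{Eis}_{P^i}\bigl(1_{U_\eta^{M^i}}\bigr).$$
The space of such maps is one-dimensional, because $S_\lambda j_{b!}$ is fully faithful and $v_K$ occurs once in the middle term of (3.3). Hence our map is a nonzero multiple of the one in Lemma 3. Its cone is $A_{\eta-\alpha_i}[1]$, which proves (3.5) for $K\cup\{i\}$.

(iii) We have $\mathrm{Eis}_{P^{i,-}}(j_!1)=j_!\mathrm{Ind}_{P^{i,-}}\delta_{P^{i,-}}$. This representation is the contragredient of $\mathrm{Ind}_{P^{i,-}}1$, so it has the quotient $1$. It has the same constituents as $\mathrm{Ind}_{P^i}1$, since both are normalized inductions of $\delta_{P^i}^{-1/2}$. The kernel of the quotient map is therefore $v_{\{i\}}$. By (ii) this gives (3.6) for $\eta=0$, and Lemma 8 gives the general case. $\square$

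For an integer $n$, write $n^-=\max(-n,0)$.

**Theorem 12.** *Let $b$ be basic and $\eta=\eta_b+\sum n_i\alpha_i$. Put $K=\{i\in\Delta_b:n_i<0\}$. Then*
$$j_b^*A_\eta\cong v_K\Bigl[\#K-2\sum_{i\in\Delta}n_i^-\Bigr].\tag{3.7}$$

**Example 13.** For $G=GL_2$ and $n\ge0$, the sheaf $A_{n\alpha}$ is constant on the bundles $\mathcal O(a)\oplus\mathcal O(-a)$ with $0\le a\le n$, and zero elsewhere. For $n<0$, its stalk at the trivial bundle is $\mathrm{St}[2n+1]$. For $G=GL_3$ we have $j^*A_{\alpha_1-2\alpha_2}=v_{\{2\}}[-3]$.

*Proof of the theorem.* By Fact 1(ii), a semistable bundle has a $P^i$-reduction of degree $\eta$ only if $\omega_i(\eta)\le0$. Conjugating by the longest Weyl element, we see that it has a $P^{i,-}$-reduction of degree $\eta$ only if $\omega_i(\eta)\ge0$. Hence (3.4) and (3.6) give
$$
\begin{aligned}
y_i&:\ j_b^*A_{\eta-\alpha_i}\xrightarrow{\sim}j_b^*A_\eta&&\text{if }\omega_i(\eta)>0,\\
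x_i'&:\ j_b^*A_\eta\xrightarrow{\sim}j_b^*A_{\eta-\alpha_i}[2]&&\text{if }\omega_i(\eta)<0.
\end{aligned}\tag{3.8}
$$
The first rule lowers every positive $n_i$ to $0$. The second raises a negative $n_i$ to $0$ if $i\notin\Delta_b$, and to $-1$ if $i\in\Delta_b$. Therefore
$$j_b^*A_\eta\cong j_b^*A_{\eta_b-\alpha_K}\Bigl[2\#K-2\sum n_i^-\Bigr],$$
and (3.5) finishes the proof. $\square$

The algebra $\mathrm{Ext}^*(A_0,A_0)=H^*(G(F),\Lambda)$ is an exterior algebra on $s$ generators of degree one [BW, X.2]. The next result determines all extension groups among the $A_\eta$. It extends the computation for generalized Steinberg representations in [D] and [O].

**Corollary 14.** *Let $\eta=\sum n_i\alpha_i$. Composition gives isomorphisms*
$$
\begin{aligned}
y_i&:\ R\mathrm{Hom}(A_0,A_{\eta-\alpha_i})\to R\mathrm{Hom}(A_0,A_\eta)&&\text{if }n_i\ge1,\\
x'_i&:\ R\mathrm{Hom}(A_0,A_\eta)\to R\mathrm{Hom}(A_0,A_{\eta-\alpha_i})[2]&&\text{if }n_i\le0.
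\end{aligned}
$$

*Proof.* We have $R\mathrm{Hom}(A_0,-)=R\mathrm{Hom}_{G(F)}(1,j^*-)$, so (3.8) covers everything except $n_i=0$.

In that case, a $P^{i,-}$-reduction of degree $\eta$ of the trivial bundle has trivial Levi bundle, by Fact 1(ii). By Frobenius reciprocity, the first term of (3.6) contributes a shift of
$$R\mathrm{Hom}_{M^i(F)}\bigl(1,\ \delta_{P^{i,-}}\otimes j^*A_\eta^{M^i}\bigr).$$
By Theorem 12, the centre of $M^i(F)$ acts on the second argument by a nontrivial character. So this complex vanishes. $\square$

In particular, $y_i$ and $x_i'$ span the Hom-spaces in which they lie. Up to scalars, they are therefore compatible with all translations. The coordinate $x_i$ on $\mathcal Y$ also gives a map $A_\eta\to A_{\eta-\alpha_i}[2]$.

**Theorem 15.** *The map $x_i:A_\eta\to A_{\eta-\alpha_i}[2]$ is nonzero. Hence it is a nonzero multiple of $x'_i$.*

We prove this in the appendix.

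## 4. The Whittaker functor

Fix a generic character $\psi$ of the unipotent radical of $B$. The Whittaker sheaf is $\mathcal W=j_!\,\text{c-Ind}\,\psi$. By the definition of $c_\psi$,
$$R\Gamma(\mathrm{Par},c_\psi A)=R\mathrm{Hom}_{G(F)}(\text{c-Ind}\,\psi,\ j^*A).\tag{4.1}$$

If a power of $\mathfrak m$ annihilates $A$, it also annihilates $c_\psi A$. We then regard $c_\psi A$ as a complex on $\mathcal Y$ supported on $\mathcal V$. The right adjoint of a linear functor commutes with the action of invertible objects. Hence
$$c_\psi(\Theta_\eta A)\cong c_\psi(A)\otimes\mathcal O(\eta),\tag{4.2}$$
naturally in $A$ and compatibly with the $x_i$.

For a representation $\pi$ of finite length, $R\mathrm{Hom}(\text{c-Ind}\,\psi,\pi)$ is the space of $\psi^{-1}$-Whittaker functionals on $\pi^\vee$, placed in degree zero. It is a line for $\mathrm{St}$ and is zero for the other $v_K$, by the heredity of Whittaker functionals [CS, Sect. 1].

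We can now state the main theorem.

**Theorem 16.** *For every quasi-split $G$, the functor $c_\psi$ is an equivalence from $\mathcal A$ to $\mathrm{Coh}(\mathrm{Par})_{\varphi_0}$, compatible with the spectral action. We have*
$$c_\psi(A_\eta)\cong\mathcal O_{\mathcal V}(\eta+\alpha_\Delta)\,[\,r+|\eta|\,].\tag{4.3}$$
*In particular, for basic $b$ and $K\subset\Delta_b$,*
$$c_\psi(j_{b!}v_K)\cong\mathcal O_{\mathcal V}(\eta_b+\alpha_{\Delta\smallsetminus K})\,[\,r-\#K+|\eta_b|\,].\tag{4.4}$$

**Example 17.** (i) For $PGL_2$, the Steinberg representation goes to $\mathcal O_{\mathcal V}$ and the trivial representation goes to $\mathcal O_{\mathcal V}(\alpha)[1]$. The trivial representation of the anisotropic inner form goes to $\mathcal O_{\mathcal V}(\alpha/2)$.

(ii) For $E_8$, the $256$ constituents $v_K$ of $\mathrm{Ind}_B^G1$ go to $\mathcal O_{\mathcal V}(\alpha_{\Delta\smallsetminus K})[8-\#K]$.

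*Proof of the theorem.* We proceed in five steps.

**1. The images of the generators.** A complex $\mathcal F$ on $\mathcal Y$ is a $Y$-graded module with pieces $\mathcal F_\eta=R\Gamma(\mathcal F\otimes\mathcal O(\eta))$. Take $\mathcal F=c_\psi(A_0)$. By (4.1), (4.2) and Theorem 12, $\mathcal F_\eta$ vanishes unless $\eta=\sum n_i\alpha_i$ with all $n_i<0$. In that case $j^*\Theta_\eta A_0=\mathrm{St}[r]$, so $\mathcal F_\eta=\Lambda[r]$.

Thus $\mathcal F[-r]$ is a sheaf whose nonzero pieces are lines. The functions $t_i$ and $z_k$ act nilpotently on each line, hence by zero. By (3.8) and Theorem 15, $x_i$ maps each nonzero $\mathcal F_\eta$ isomorphically onto $\mathcal F_{\eta-\alpha_i}$. So $\mathcal F[-r]$ is free over $\Lambda[x_i:i\in\Delta]$ on one generator of degree $-\alpha_\Delta$. That is,
$$c_\psi(A_0)=\mathcal O_{\mathcal V}(\alpha_\Delta)[r].$$
Now (4.2) gives (4.3), and (3.5) gives (4.4).

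**2. Extensions on the spectral side.** Over $R=\Lambda[t,x]/(tx)$, the module $R/t$ has the periodic resolution
$$\cdots\to R\xrightarrow{t}R\xrightarrow{x}R\xrightarrow{t}R.$$
Its Ext algebra is $\Lambda[x,u]/(xu)$, where $u$ is the periodicity operator, of degree two. Take the tensor product of these resolutions over $\Delta$ with the Koszul complex of the $z_k$. This gives
$$\bigoplus_{\eta\in Y}\mathrm{Ext}^*(\mathcal O_{\mathcal V},\mathcal O_{\mathcal V}(\eta))={\textstyle\bigwedge}^*(\Lambda^s)\otimes\bigotimes_{i\in\Delta}\Lambda[x_i,u_i]/(x_iu_i).\tag{4.5}$$
Here $x_i$ has weight $-\alpha_i$ and degree $0$, and $u_i$ has weight $\alpha_i$ and degree $2$. The exterior generators have weight $0$ and degree $1$.

Let $\eta=\sum n_i\alpha_i$. We read off that $u_i$ is an isomorphism from weight $\eta-\alpha_i$ to weight $\eta$ if $n_i\ge1$. Likewise $x_i$ is an isomorphism from weight $\eta$ to weight $\eta-\alpha_i$ if $n_i\le0$.

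**3. The image of $y_i$.** By (4.3) and (4.5), $c_\psi(y_i)$ is a multiple of $u_i$. We claim that it is nonzero.

We use first-order deformations. Let $\theta:T(F)\to1+\varepsilon\Lambda$ be an unramified character, with $\varepsilon^2=0$. It defines a vector in $X^*(T)^\Gamma\otimes\Lambda=\mathrm{Lie}\,H$. By [FS, IX.6.4 and Cor. IX.7.3], $\mathcal O(\mathrm{Par})$ acts on $\mathrm{Ind}_B^G\theta$ through the corresponding deformation of $\varphi_0$. Consequently:

(a) if $\theta\ne1$, some element of $\mathfrak m$ acts by $\varepsilon$;

(b) if the vector of $\theta$ is not central in $\widehat{\mathfrak g}$, some $t_k$ acts by a nonzero multiple of $\varepsilon$.

Put $E=\mathrm{Ind}_{P^i}^G\mathrm{St}_{M^i}$. It is the middle term of (3.3) for $K=\Delta\smallsetminus\{i\}$. By the proof of Proposition 11(ii), the class of this extension is a nonzero multiple of a translate of $y_i$. So, up to a twist and a scalar, $c_\psi(y_i)$ is the connecting map of the triangle
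$$\mathcal O_{\mathcal V}(\alpha_i)[1]\longrightarrow c_\psi(j_!E)\xrightarrow{\ p\ }\mathcal O_{\mathcal V}.$$
Suppose that $c_\psi(y_i)=0$. Then $p$ has a section. Both $p$ and its section induce isomorphisms on $R\Gamma$, because $R\Gamma(\mathcal O_{\mathcal V}(\alpha_i))=0$.

Choose a character $\theta$ of $M^i(F)$ as in (b), and put
$$E'=\mathrm{Ind}_{P^i}^G(\mathrm{St}_{M^i}\otimes\theta).$$
This is a quotient of $\mathrm{Ind}_B^G\theta$ and an extension of $E$ by $E$. By (4.1), $R\Gamma(c_\psi j_!E')$ is free of rank one over $\Lambda[\varepsilon]$. So some $t_k$ acts nontrivially on it.

Pull back the extension $c_\psi(j_!E')$ along the section, and push it out along $p$. We obtain a sheaf $\mathcal N$, which is an extension of $\mathcal O_{\mathcal V}$ by $\mathcal O_{\mathcal V}$ and has the same global sections as $c_\psi(j_!E')$. Multiplication by $x_k$ is injective on $\mathcal N$. Since $t_kx_k=0$, the function $t_k$ annihilates $\mathcal N$. This contradiction proves the claim.

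**4. The central directions.** Consider the homomorphism
$$c_\psi:\mathrm{Ext}^*(j_!\mathrm{St},j_!\mathrm{St})\to\mathrm{Ext}^*(\mathcal O_{\mathcal V},\mathcal O_{\mathcal V}).$$
Both sides are exterior algebras on $s$ generators of degree one. On the left this holds because $j_!\mathrm{St}$ is a shifted translate of $A_0$.

The characters $\theta:G(F)\to1+\varepsilon\Lambda$ form a space of dimension $s$. Each gives a self-extension $\mathrm{St}\otimes\theta$, whose class depends linearly on $\theta$. If $\theta\ne1$, then by (a) the ideal $\mathfrak m$ does not annihilate $c_\psi j_!(\mathrm{St}\otimes\theta)$, so this extension of $\mathcal O_{\mathcal V}$ is not split. The homomorphism is therefore bijective in degree one, and hence in all degrees.

**5. Conclusion.** By (4.2), full faithfulness amounts to the bijectivity of
$$\Phi_\eta:R\mathrm{Hom}(A_0,A_\eta)\to R\mathrm{Hom}(c_\psi A_0,c_\psi A_\eta)$$
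for all $\eta$. If $\eta\notin\sum\mathbb Z\alpha_i$, both sides vanish. The map $\Phi_0$ is bijective by Step 4.

Let $\eta=\sum n_i\alpha_i$. If $n_i\ge1$, then $y_i$ identifies $\Phi_{\eta-\alpha_i}$ with $\Phi_\eta$, by Corollary 14 and Steps 2 and 3. If $n_i\le0$, then $x_i$ identifies them up to a shift, by Corollary 14, Theorem 15 and Step 2. Hence every $\Phi_\eta$ is bijective.

A coherent sheaf supported on $\mathcal V$ has a finite filtration by $\mathcal O_{\mathcal V}$-modules. These are graded modules over a polynomial ring, so they have finite resolutions by sums of the $\mathcal O_{\mathcal V}(\eta)$. Essential surjectivity now follows from (4.3). $\square$

## 5. Applications to principal series

We now describe $\mathcal A$ without Hecke operators. For $d\in Y$, let $1_d$ be the constant sheaf on the component of degree $d$ of $\mathrm{Bun}_T$.

**Proposition 18.** *(i) The category $\mathcal A$ is the thick subcategory generated by the $\mathrm{Eis}_{B'}(1_d)$, where $d\in Y$ and $B'$ runs over the rational Borel subgroups containing $T$.*

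*(ii) Let $b\in B(G)$ be arbitrary, and let $\pi$ be a constituent of an unramified principal series of $G_b(F)$. If $j_{b!}\pi\in\mathcal D$, then $j_{b!}\pi\in\mathcal A$.*

*Proof.* We begin with a general remark. An irreducible representation $\pi$ with cuspidal support $(L,\tau)$ lies in the thick subcategory generated by the normalized inductions of $\tau$ from the parabolic subgroups with Levi subgroup $L$.

Indeed, all these are compact objects in the category of complexes supported at the corresponding point of the Bernstein variety. Suppose that a complex in this category is right orthogonal to all the inductions. By second adjointness, the generalized $\tau$-parts of its Jacquet modules vanish, so the complex is zero. Thus the inductions are compact generators, and the remark follows from [N].

(i) The sheaf $\mathrm{Eis}_{B'}(1_0)$ is the extension by zero of a principal series whose constituents are the $v_K$. So it lies in $\mathcal A$. Conversely, $j_!1$ lies in the thick subcategory generated by these sheaves, by the remark. Now translate, using Lemma 8.

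(ii) By the remark, Fact 1(iii) and the transitivity of Eisenstein series, it suffices to treat a normalized Eisenstein series of $j_{b_L!}1\otimes\tau$. Here $L$ is a standard Levi subgroup of $G$, $b_L$ is basic in $L$, and $\tau$ is an unramified character of $L^{\rm ab}(F)$.

Apply Corollary 10 and part (i) to $L$. They show that this sheaf lies in the thick subcategory generated by normalized Borel Eisenstein series of the character $\theta=\delta_{B\cap L}^{-1/2}\tau$ of $T(F)$, in various degrees.

By Lemma 7, the trivial representation of $L_{b_L}(F)$ has the same parameter as that of $L(F)$. Parameters are compatible with twists, with parabolic induction and with $j_{b!}$ [FS, IX.6–IX.7]. Hence the parameter of $\theta$ is $\widehat G$-conjugate to $\varphi_0$.

Since $\varphi_0(\gamma)$ has centralizer $\widehat T$, a conjugating element normalizes $\widehat T$, and its image in the Weyl group is $\Gamma$-fixed. So $\theta$ is conjugate to $\delta_B^{-1/2}$ under the relative Weyl group. Its Eisenstein series are therefore shifts of the generators in (i). $\square$

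**Corollary 19.** *Suppose that, for every $b\in B(G)$, every irreducible $\pi$ with $j_{b!}\pi\in\mathcal D$ is a constituent of an unramified principal series. Then $c_\psi$ is an equivalence from the category of all compact sheaves with parameter $\varphi_0$ to $\mathrm{Coh}(\mathrm{Par})_{\varphi_0}$.*

*Proof.* Let $A\in\mathcal D$ be compact. For an open immersion $u$ we have
$$\mathrm{End}(u_!u^*A)=\mathrm{Hom}(u_!u^*A,A),$$
so $u_!u^*A\in\mathcal D$. Hence the finitely many nonzero $j_{b!}j_b^*A$ lie in $\mathcal D$.

Each $j_b^*A$ is bounded, with finitely generated cohomology. By the hypothesis and the last proof, only finitely many cuspidal supports occur in it. So the cohomology has finite length. Proposition 18(ii) gives $A\in\mathcal A$, and Theorem 16 applies. $\square$

## Appendix: the monodromy

**Proof of Theorem 15.** The maps $x_i$ on the various $A_\eta$ are translates of one another. Suppose that they vanish. We shall deduce that a Tate curve has trivial monodromy.

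Choose a sufficiently regular dominant $\lambda\in X^\Gamma$. Let $V=V_\lambda^*$, extended to the $L$-group so that $\Gamma$ fixes a lowest weight vector $v_0$. By Corollary 10, $A_{\lambda-\alpha_i}=1_{U_{\lambda-\alpha_i}}$. Put
$$\mathcal K=j^*T_VA_{\lambda-\alpha_i}\,[-|\lambda|]\,(-|\lambda|/2).$$

Let $\overline{\mathrm{Gr}}$ be the Schubert variety of modifications of the trivial bundle attached to $V$, and let $\mathrm{Gr}$ be its open cell. Normalize its intersection complex $\mathrm{IC}$ to be $\Lambda$ on $\mathrm{Gr}$. Then, equivariantly for $G(F)\times W_F$,
$$\mathcal K=\mathrm{fib}\bigl(R\Gamma(\overline{\mathrm{Gr}},\mathrm{IC})\to R\Gamma(Z,\mathrm{IC})\bigr),\tag{6.1}$$
where $Z$ is the closed locus of modifications lying outside $U_{\lambda-\alpha_i}$.

*A class killed by the monodromy.* By (2.2),
$$\mathcal K=\bigoplus_\beta V^{-\lambda+\beta}\otimes j^*A_{\beta-\alpha_i}[-|\beta|].$$
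For a simple coroot $\beta$ in the orbit $i$, the summand is the trivial representation in degree two. Let $e_\beta$ be the simple root vectors of the pinning of $\widehat G$. The vector $v_1=\sum_{\beta\in i}e_\beta v_0$ then defines a map
$$a:1[-2]\to\mathcal K$$
in the derived category of representations of $G(F)$. We have $f_kv_1=0$ for $k\ne i$. So our assumption and (2.2) give
$$N\circ a=0.\tag{6.2}$$

The image of $a$ in $H^2(\overline{\mathrm{Gr}},\mathrm{IC})$ is nonzero. Indeed, the map $\mathcal K\to R\Gamma(\overline{\mathrm{Gr}},\mathrm{IC})$ comes from $1_{U_{\lambda-\alpha_i}}\to\Lambda_\lambda$. The equivalence $S_{-\lambda+\beta}$ takes this to a nonzero map $j_!1\to\Lambda_0$, which is an isomorphism on the stalk at the trivial bundle.

The boundary of $\mathrm{Gr}$ has codimension at least two. By the cosupport condition on $\mathrm{IC}$, the restriction
$$H^2(\overline{\mathrm{Gr}},\mathrm{IC})\to H^2(\mathrm{Gr},\Lambda)$$
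is injective. The Białynicki-Birula map from $\mathrm{Gr}$ to the variety $\mathrm{Fl}$ of Borel subgroups is an iterated affine bundle [FS, VI.2]. So $a$ gives a nonzero class $e\in H^2(\mathrm{Fl},\Lambda)$.

Since $v_1$ is $\Gamma$-fixed, $W_F$ acts on $e$ by $\chi$. Thus, after a Tate twist, $e$ is a nonzero $\Gamma$-invariant element of the weight lattice tensored with $\Lambda$.

*Restriction to a Tate curve.* The cell $\mathrm{Gr}$ contains a rational $T$-fixed point whose modified bundle has slope $\lambda$. The $G(F)$-orbit of this point lies in $Z$ and maps isomorphically onto $\mathrm{Fl}(F)$. Restriction in (6.1) therefore gives an equivariant map
$$\mathcal K\to\mathrm{fib}\bigl(R\Gamma(\mathrm{Fl},\Lambda)\to R\Gamma(\mathrm{Fl}(F),\Lambda)\bigr).\tag{6.3}$$

Choose $k\in\Delta$ with $\langle e,\alpha_k\rangle\ne0$. Let $L$ be the standard Levi subgroup whose simple coroots form the orbit $k$, and let $\zeta\in X^\Gamma$ be the sum of its positive coroots. Take a general point $p$ of the flag variety of $L$, defined over a finite extension of $F$.

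The map $z\mapsto\zeta(z)p$ extends to $\mathbb P^1\to\mathrm{Fl}$. It sends $0$ and $\infty$ to the rational points given by $B\cap L$ and its opposite. The pullback of $e$ has degree $\pm2\langle e,\zeta\rangle\ne0$.

Let $\varpi$ be a uniformizer of $F$. Our map is equivariant for $\mathbb Z$, acting through $\varpi$ on $\mathbb P^1$ and through $\zeta(\varpi)$ on $\mathrm{Fl}$. Pulling back (6.3), we obtain from $a$ a class
$$a'\in H^2\bigl(\mathbb Z,R\Gamma_c(\mathbb G_m,\Lambda)\bigr)=H^1(\mathbb G_m/\varpi^{\mathbb Z},\Lambda).$$
The equality holds because the cohomology of $\mathbb Z$ is its homology shifted by one.

The spectral sequence for $\mathbb Z$ gives the usual extension
$$0\to\Lambda\to H^1(\mathbb G_m/\varpi^{\mathbb Z},\Lambda)\to\Lambda(-1)\to0 .$$
The image of $a'$ in $\Lambda(-1)=H^2(\mathbb P^1,\Lambda)$ is the pullback of $e$, which is nonzero. The class of this extension is the Kummer class of $\varpi$, so the kernel of the monodromy is exactly the subspace $\Lambda$. Hence $Na'\ne0$, contradicting (6.2). $\square$

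## References

[BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Coherent Springer theory and the categorical Deligne–Langlands correspondence*, Invent. Math. 235 (2024).

[BG] A. Braverman, D. Gaitsgory, *Geometric Eisenstein series*, Invent. Math. 150 (2002).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., Amer. Math. Soc., 2000.

[C] N. Castro, *The categorical Fargues–Scholze correspondence at generic parameters*, arXiv:2610.38954.

[CFS] M. Chen, L. Fargues, X. Shen, *On the structure of some $p$-adic period domains*, Camb. J. Math. 9 (2021).

[CS] W. Casselman, J. Shalika, *The unramified principal series of $p$-adic groups II. The Whittaker function*, Compositio Math. 41 (1980).

[D] J.-F. Dat, *Espaces symétriques de Drinfeld et correspondance de Langlands locale*, Ann. Sci. École Norm. Sup. 39 (2006).

[F] L. Fargues, *Geometrization of the local Langlands correspondence: an overview*, arXiv:1602.00999.

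[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GHILZ] I. Gleason, L. Hamann, A. Ivanov, J. Lourenço, K. Zou, *On the schematic and analytic constructions of the local Langlands category*, arXiv:2606.02799.

[Ham] L. Hamann, *Geometric Eisenstein series, intertwining operators, and Shin's averaging formula*, arXiv:2209.08175.

[Han] D. Hansen, *Beijing notes on the categorical local Langlands conjecture*, arXiv:2310.04533.

[He] E. Hellmann, *On the derived category of the Iwahori–Hecke algebra*, Compositio Math. 159 (2023).

[HHS] L. Hamann, D. Hansen, P. Scholze, *Geometric Eisenstein series I: finiteness theorems*, arXiv:2409.07363.

[HI] L. Hamann, N. Imai, *Dualizing complexes on the moduli of parabolic bundles*, arXiv:2401.06342.

[HM] D. Hansen, L. Mann, *The categorical local Langlands conjecture*, preprint, 2026.

[L] D. Luna, *Slices étales*, Mém. Soc. Math. France 33 (1973).

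[N] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[O] S. Orlik, *On extensions of generalized Steinberg representations*, J. Algebra 293 (2005).

[Zh] X. Zhu, *Tame categorical local Langlands correspondence*, arXiv:2504.07482.

[Zo] K. Zou, *The categorical form of Fargues' conjecture for tori*, arXiv:2202.13238.
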